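# The end of leapfrogging for vortex rings in the 3D Gross–Pitaevskii equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** García, Hassainia and Hmidi proved that two vortex rings in an incompressible Euler fluid can leapfrog forever. We prove that the quantized rings of the Gross–Pitaevskii equation cannot, although both models have the same limiting filament system. For core size $\varepsilon$, no finite-energy axisymmetric solution stays near a compact family of two-ring leapfrogging states for longer than a multiple of $\varepsilon^{-5}|\ln\varepsilon|^{-4}$. This is the time scale predicted by the theory of vortex sound. Closeness is required only in a ball around the rings, and the total energy is arbitrary. Periodic and quasi-periodic leapfrogging are therefore impossible in this regime, and long episodes of leapfrogging cannot recur indefinitely. For well-prepared data, the relative orbit widens at a definite rate until it has moved by an amount independent of $\varepsilon$. The proof tests the exact conservation laws against a free sound wave focused on the rings.

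## 1. Introduction

Helmholtz [16] predicted that two coaxial vortex rings of the same orientation pass through each other in turn. The reduced equations for thin rings have periodic orbits, which suggests that the exchange never stops. The question is whether the full equations agree. For the incompressible Euler equations, García, Hassainia and Hmidi [10] gave a positive answer by constructing solutions that are periodic in a translating frame.

They also point to a second model in which rings leapfrog, the Gross–Pitaevskii equation of a superfluid:
$$
i\partial_tu+\Delta u+\varepsilon^{-2}(1-|u|^2)u=0,\qquad (t,x)\in\mathbb R\times\mathbb R^3. \tag{1.1}
$$
Here Jerrard and Smets [17] justified any fixed number of passages as $\varepsilon\to0$. We show that the question of eternal leapfrogging has the opposite answer for (1.1). The reason is that this equation carries sound, with speed $\sqrt2/\varepsilon$.

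We identify axisymmetric maps with maps on $\mathbb H=\{(r,z):r>0\}$, and write
$$
L=|\ln\varepsilon|,\qquad \eta=|u|^2-1,\qquad j=\operatorname{Im}(\bar u\nabla u),\qquad Ju=\tfrac12(\partial_rj_z-\partial_zj_r),
$$
$$
e(u)=\tfrac12|\nabla u|^2+\frac{\eta^2}{4\varepsilon^2},\qquad E(u)=\int_{\mathbb H}e(u)\,r\,dr\,dz .
$$
Equation (1.1) is globally well posed in the energy space, and $E$ is conserved [12].

### 1.1. Main contribution

Fix $N\geqslant2$. In the leapfrogging regime the cores lie at the points
$$
a_i=(R,Z)+L^{-1/2}b_i,\qquad b\in\mathcal C:=\Big\{b\in(\mathbb R^2)^N:\ \sum_ib_i=0,\ \ b_i\ne b_j\text{ for }i\neq j\Big\}. \tag{1.2}
$$
Set $(x,y)^\perp=(-y,x)$ and $b_{ij}=b_i-b_j$. For $R=1$, the limiting filament system in the time $s=Lt$ is
$$
b_i'=F_i(b):=\nabla_{b_i}^\perp h(b),\qquad h(b)=2\sum_{i<j}\ln|b_{ij}|+\frac12\sum_ib_{i,1}^2. \tag{1.3}
$$
For $N=2$ this is, up to normalization, the limiting system of [10], and all its orbits are periodic.

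Let $\alpha_{ij}$ be the polar angle of $b_{ij}$, and set
$$
q(b)=\sum_{i<j}\cos2\alpha_{ij}.
$$
We call a compact set $\mathcal K\subset\mathcal C$ *radiating* if it contains no complete orbit of (1.3) along which $q$ is constant. **For $N=2$ every compact set is radiating**, because $\alpha_{12}'=4|b_{12}|^{-2}+\cos^2\alpha_{12}>0$.

We measure closeness to a system of rings as in [17]. For $a=(r,z)$ and $a'=(r',z')$, let
$$
G(a,a')=\sqrt{rr'}\int_0^\pi\frac{\cos\vartheta\,d\vartheta}{\big(2-2\cos\vartheta+|a-a'|^2/(rr')\big)^{1/2}} .
$$
The energy of $N$ standard rings at $a_i=(r_i,z_i)$ is, up to $o(1)$,
$$
H_\varepsilon(a)=\pi\sum_ir_i\Big(\ln\frac{r_i}\varepsilon+\gamma_0\Big)+\pi\sum_{i\ne j}G(a_i,a_j),
$$
where $\gamma_0$ is a universal constant [17, Lemma 1]. Let $J_a$ be $\pi$ times the sum of the Dirac masses at the $a_i$. Let $\|\cdot\|_*$ be the norm dual to the $1$-Lipschitz functions that vanish for $r\leqslant1/4$. An axisymmetric map $u$ is *$\delta$-prepared at $a$* if
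$$
L\,\|Ju-J_a\|_*+[E(u)-H_\varepsilon(a)]^+\leqslant\delta .
$$
We denote by $\mathcal A_\delta$ the set of configurations (1.2) with $b\in\mathcal K$, $|R-1|\leqslant\delta$ and $Z\in\mathbb R$.

**Definition 1.1.** Fix $\mathcal K$, $\delta>0$ and $\rho\in(0,\infty]$. A solution *leapfrogs* on a time interval $I$ if there is a continuous path $a:I\to\mathcal A_\delta$ with the following property. For each $t\in I$, in the ball of radius $\rho$ centred at $(0,0,Z(t))$, the map $u(t)$ coincides with some map that is $\delta$-prepared at $a(t)$.

No law of motion is assumed for $a(t)$.

**Theorem 1.1.** *Let $\mathcal K$ be radiating. There exist $\delta,\varepsilon_0,C>0$ such that the following holds for all $\varepsilon<\varepsilon_0$, $\mathcal E\geqslant1$, $\rho\geqslant\mathcal E^2/\varepsilon$, and every axisymmetric finite-energy solution $u$ of (1.1).*

*(i) If $u$ leapfrogs on $I$, and its energy outside the ball is at most $\mathcal E$ during $I$, then*
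$$
|I|\leqslant C\,\mathcal E\,\varepsilon^{-5}L^{-4}.
$$

*(ii) If $E(u)\leqslant\mathcal E$, and $u$ leapfrogs on disjoint intervals $I_k$ with $|I_k|\geqslant C\mathcal E^2/L$, then*
$$
\sum_k|I_k|\leqslant C\,\mathcal E\,\varepsilon^{-5}L^{-3}.
$$

One may always take $\mathcal E=1+E(u)$. Hence no finite-energy solution leapfrogs on a half-line, periodically or otherwise, and each has only finitely many disjoint long episodes. The second theorem gives the direction of the drift for the data considered in [17].

**Theorem 1.2.** *Let $N=2$, $b^0\in\mathcal C$ and $\mathcal K=\{|h-h(b^0)|\leqslant1\}$. There exist $\delta,\beta,c,C>0$ with the following property. Suppose that, as $\varepsilon\to0$, the data $u_\varepsilon(0)$ are $o(1)$-prepared at $a^0_i=(1,0)+L^{-1/2}b_i^0$. Then, for small $\varepsilon$, the solution leapfrogs with $\rho=\infty$ on an interval $[0,T_\varepsilon]$ with $T_\varepsilon\leqslant C\varepsilon^{-5}L^{-4}$. Moreover,*
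$$
h(b(t))\geqslant h(b^0)+c\,\varepsilon^5L^4\,t-o(1)\quad\text{uniformly on }[0,T_\varepsilon],\qquad h(b(T_\varepsilon))\geqslant h(b^0)+\beta .
$$

**Remark 1.1 (Time scale).** The rings form an acoustic quadrupole of size one and frequency of order $L$. Lighthill's formula then predicts a radiated power of order $\varepsilon^5L^4$. Theorem 1.1(i) and Theorem 1.2 attain this order, including the logarithm.

**Remark 1.2 (More rings).** For $N\geqslant3$, any periodic orbit along which $q$ is not constant is a radiating set. By compactness, so are its small closed neighbourhoods.

**Remark 1.3 (What is not proved).** We give no matching lower bound on the lifetime. We also do not show that the rings finally separate. Theorem 1.1 says that they leave $\mathcal A_\delta$ or that the solution ceases to be prepared in the ball. Excluding the second possibility would require a decay theory for large perturbations.

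### 1.2. Previous results on vortex rings

For the Euler equations, leapfrogging on finite intervals was obtained by Dávila, del Pino, Musso and Wei [6], by Buttà, Cavallaro and Marchioro [3], and by Donati, Hientzsch, Lacave and Miot [9]. Periodic solutions were constructed in the plane by Hassainia, Hmidi and Masmoudi [15], and for rings in [10].

For (1.1), travelling rings were constructed by Bethuel, Orlandi and Smets [2]. General filaments are studied in the recent work [8]. The closest earlier result is [17], whose stability estimate grows exponentially with the number of passages. Computations in [4] show weak instabilities of leapfrogging. Virial criteria that exclude some breathers on a nonzero background are given in [1].

The mechanism we use is well known in physics. It goes back to Lighthill [21], and for vortex rings to Möhring [22] and to Kambe and Minota [19]. Radiation by quantized vortices was computed formally in [23, 20, 11]. Rigorous radiation damping of small oscillations was developed by Soffer and Weinstein [24]. Gravejat [13] used the Fourier transform of the density equation to exclude supersonic travelling waves of (1.1).

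### 1.3. Sketch of the proof

◇ **Step 1: The quadrupole.** The density $\eta$ solves a linear dispersive wave equation, driven by a stress tensor that the energy bounds in $L^1$. In Section 3 we show that one combination of its components, integrated near the rings, equals a constant minus $8\pi^2q(b)$, weakly in time. We also show that $b$ nearly solves (1.3). Thus $q(b)$ keeps oscillating in a fixed frequency band.

◇ **Step 2: A test wave.** In Section 4 we construct a free sound wave whose Hessian at the rings oscillates in phase with $q(b)$. The Hessian is bounded everywhere and decays away from the rings.

◇ **Step 3: Comparison.** Over a time $T$, the stress does work proportional to $T$ against this wave. An exact identity bounds that work by the energy norm of the wave, which is proportional to $\sqrt T$. This bounds $T$ (Section 5).

### 1.4. Differences and challenges compared to previous works

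The loss of energy per passage is of order $\varepsilon^5L^3$, far below the errors in the filament approximation. Besides, the remainder may contain waves and small vortices that we cannot follow. The duality argument avoids both difficulties. It needs the quadrupole only to a fixed relative accuracy, and it sees the remainder only through its energy.

One further difficulty is that each core carries a stress of size $L$, while the signal has size one. We choose the components so that the isotropic part of this stress cancels, and we remove the rest by averaging in time.

## 2. Axisymmetric 3D Gross–Pitaevskii equation

Constants $c,C$ depend only on $\mathcal K$. The number $\delta$ is small, and $\varepsilon$ is small in terms of $\mathcal K$ and $\delta$. Integrals over subsets of $\mathbb H$ are taken with respect to $dr\,dz$.

### 2.1. Conservation laws

Finite-energy solutions satisfy, in the sense of distributions,
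$$
\partial_t\eta+2\operatorname{div}j=0,\qquad \partial_tj+\nabla\big(\varepsilon^{-2}\eta-\tfrac12\Delta\eta\big)+\operatorname{div}\Pi=0, \tag{2.1}
$$
where
$$
\Pi=2\operatorname{Re}(\nabla u\otimes\nabla\bar u)+\frac{\eta^2}{2\varepsilon^2}\operatorname{Id}.
$$
We have $|\Pi|\leqslant Ce(u)$ and $|j|\leqslant(1+|\eta|)|\nabla u|$.

Let $w$ be a real solution of $\partial_t^2w=2\varepsilon^{-2}\Delta w-\Delta^2w$ with Schwartz data. Testing (2.1) with $\partial_tw$ and $\nabla w$ gives the dual form of Lighthill's equation:
$$
\frac{d\Lambda}{dt}=\int_{\mathbb R^3}\Pi:\nabla^2w\,dx,\qquad \Lambda(t):=\int_{\mathbb R^3}\big(j\cdot\nabla w-\tfrac12\eta\,\partial_tw\big)\,dx. \tag{2.2}
$$

Next let $\zeta\in C_c^\infty(\mathbb H)$, and test with the axisymmetric field $r^{-1}\nabla^\perp\zeta$, which is divergence free in $\mathbb R^3$. With $\mathsf S_{kl}=\operatorname{Re}(\partial_ku\,\partial_l\bar u)$ for $k,l\in\{r,z\}$, we get
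$$
\frac d{dt}\int_{\mathbb H}\zeta\,Ju=\int_{\mathbb H}\mathcal M_\zeta:\mathsf S, \tag{2.3}
$$
where
$$
\mathcal M_\zeta:\mathsf S=(\mathsf S_{rr}-\mathsf S_{zz})\,\partial_{rz}\zeta+\mathsf S_{rz}(\partial_{zz}\zeta-\partial_{rr}\zeta)+\frac1r\big(\mathsf S_{rz}\partial_r\zeta-\mathsf S_{rr}\partial_z\zeta\big).
$$

### 2.2. Prepared states

Let $v_a=-r^{-1}\nabla^\perp\sum_iG(\cdot,a_i)$ be the Biot–Savart field of the rings. It is divergence free in $\mathbb R^3$ and decays like the inverse cube of the distance. Near the cores,
$$
v_a(X)=\sum_i\Big(\frac{(X-a_i)^\perp}{|X-a_i|^2}+O\big(1+\big|\ln|X-a_i|\big|\big)\Big).
$$
The classical expansion of $G$ (see [10, Appendix C]) shows that, near $\mathcal A_\delta$, we have $|\nabla H_\varepsilon|\leqslant CL$ and
$$
H_\varepsilon(a)=\Gamma_\varepsilon(R)-2\pi R\sum_{i<j}\ln|b_{ij}|+O(L^{-1/2}\ln L). \tag{2.4}
$$
Here $\Gamma_\varepsilon(R)=\pi NLR+O(\ln L)$ in the $C^1$ norm.

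We use three published static estimates. The first is a special case of [17, Proposition 1].

**Proposition 2.1 (Jerrard–Smets).** *Suppose that $\frac12\leqslant r_i\leqslant2$, that $8/L\leqslant|a_i-a_j|\leqslant1$ for $i\neq j$, and that $u$ is $\frac14$-prepared at $a$. For small $\varepsilon$ there are points $\xi^*_1,\dots,\xi_N^*$ such that $\|Ju-J_{\xi^*}\|_*\leqslant\varepsilon L^C$ and*
$$
\int_{\mathbb H\setminus\bigcup B(\xi_i^*,\varepsilon^{2/3})}\Big(e(|u|)+\Big|\frac j{|u|}-v_{\xi^*}\Big|^2\Big)r\leqslant C\big([E(u)-H_\varepsilon(\xi^*)]^++\varepsilon^{1/3}L^C\big).
$$

The other two are planar estimates of Jerrard and Spirn [18]. Let $U\subset\mathbb R^2$ be bounded and open, let $\mathsf e=\int_Ue(u)$, and let $\zeta$ range over the $1$-Lipschitz functions that vanish on $\partial U$. Then, with an absolute constant $C$,
$$
\mathsf e\leqslant\tfrac\pi2L\quad\Longrightarrow\quad\sup_\zeta\Big|\int_U\zeta Ju\Big|\leqslant C\sqrt\varepsilon\,\mathsf e. \tag{2.5}
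$$
If $U$ is a disc of centre $X$ and radius $\ell\geqslant\varepsilon$, then
$$
\sup_\zeta\Big|\int_U\zeta Ju-\pi\zeta(X)\Big|\leqslant\frac\ell C\quad\Longrightarrow\quad\mathsf e\geqslant\pi\ln\frac\ell\varepsilon-C. \tag{2.6}
$$

**Lemma 2.1.** *Let $u$ be $\delta$-prepared at $a\in\mathcal A_\delta$. After relabelling, $|\xi^*-a|\leqslant C\delta/L$. Take any $\xi$ with $|\xi-\xi^*|\leqslant\varepsilon^{1/3}$, and set $D_i=B(\xi_i,L^{-2})$, $\Omega=\mathbb H\setminus\bigcup D_i$, and*
$$
\Sigma=E(u)-H_\varepsilon(\xi),\qquad \mathcal D=\int_\Omega\big(|\nabla u-iuv_\xi|^2+\varepsilon^{-2}\eta^2\big)r .
$$
*Then:*

1. *$\|Ju-J_\xi\|_*\leqslant C\varepsilon^{1/3}$ and $-\varepsilon^{1/4}\leqslant\Sigma\leqslant C\delta$.*
2. *$\mathcal D\leqslant C(\Sigma^++\varepsilon^{1/4})\leqslant C\delta$.*
3. *The potential energy $V=\int_{\mathbb H}\frac{\eta^2}{4\varepsilon^2}r$ equals $\frac\pi2N+O(\sqrt\delta)$.*
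4. *$\int_{D_i}|\nabla u|^2=2\pi L+O(\ln L)$.*

*Proof.* Testing $J_a-J_{\xi^*}$ with a cone centred at each $a_i$ gives $|\xi^*-a|\leqslant C\delta/L$. Since $|\nabla H_\varepsilon|\leqslant CL$, this proves (1), apart from the lower bound on $\Sigma$.

For the lower bound, suppose that $\sigma=H_\varepsilon(\xi^*)-E(u)>0$. Add to $u$ a multiple of a bump supported in a disc $U\subset\{r<1/4\}$, so that the new map $u'$ has energy $H_\varepsilon(\xi^*)$. Its Jacobian is unchanged in $\{r>1/4\}$. Proposition 2.1 therefore applies to $u'$ and gives points $\xi'$ within $\varepsilon L^C$ of $\xi^*$. It follows that
$$
\sigma\leqslant\int_Ue(u')r\leqslant\varepsilon^{1/3}L^C+C\int_U|v_{\xi'}|^2r .
$$
Sending $U$ to infinity along the axis gives $\sigma\leqslant\varepsilon^{1/3}L^C$, which completes (1).

For (2), use Proposition 2.1 and the identity
$$
|\nabla u-iuv|^2=\big|\nabla|u|\big|^2+\Big|\frac j{|u|}-|u|v\Big|^2,
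$$
together with $|v_\xi|\leqslant CL^2$ on $\Omega$ and $\int_\Omega|v_\xi-v_{\xi^*}|^2r\leqslant\varepsilon^{2/3}L^C$.

For (3) we vary the parameter, as in [7]. The lower bound just proved used only the localization of the Jacobian. It therefore holds with $\varepsilon$ replaced by $\varepsilon(1+\lambda)^{-1/2}$ for $|\lambda|\leqslant1/2$. This gives
$$
\lambda V\geqslant\frac\pi2\ln(1+\lambda)\sum_ir(\xi_i)-C\delta .
$$
Now take $\lambda=\pm\sqrt\delta$.

Finally, (2.6) gives $\int_{D_i}e(u)\geqslant\pi L-C\ln L$ for every $i$, while $E(u)\leqslant\pi L\sum_ir(\xi_i)+C\ln L$ by (2.4). Hence $\int_{D_i}e(u)=\pi L+O(\ln L)$, and (4) follows from (3). ∎

We record two consequences. For $U\subset\Omega$,
$$
\int_Ue(u)r\leqslant C\mathcal D+C\int_U|v_\xi|^2r. \tag{2.7}
$$
Next, let $\mathcal N$ be a matrix field with $|\mathcal N|\leqslant Br$ and $\int_\Omega|\mathcal N|^2|v_\xi|^2r^{-1}\leqslant B^2$. Then
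$$
\Big|\int_\Omega\mathcal N:(\mathsf S-v_\xi\otimes v_\xi)\Big|\leqslant CB\sqrt\delta. \tag{2.8}
$$
Indeed, with $d=|\nabla u-iuv_\xi|$ we have $|\mathsf S-v_\xi\otimes v_\xi|\leqslant|\eta||v_\xi|^2+2(1+|\eta|)|v_\xi|d+d^2$, and the Cauchy–Schwarz inequality applies.

### 2.3. Momentum

The next lemma is needed only for Theorem 1.2. Let $\chi_1\in C_c^\infty(\mathbb R^3)$ be radial and equal to $1$ near $0$. Set $P_n(u)=\int_{\mathbb H}r^2\chi_1(\cdot/n)\,Ju$.

**Lemma 2.2.** *Along a solution, $|\frac d{dt}P_n|\leqslant CE(u)/n$. In the setting of Lemma 2.1, for all large $n$,*
$$
L\Big|P_n(u)-\pi\sum_ir(\xi_i)^2\Big|\leqslant C\sqrt\delta\,\Sigma^++CL^{-2}.
$$

*Proof.* The field $r^{-1}\nabla^\perp(r^2\chi_1(\cdot/n))$ is smooth and divergence free in $\mathbb R^3$, with gradient $O(1/n)$. Its integral against $j$ is $-4\pi P_n$, so the first claim follows from (2.1).

For the second, take a partition of unity in $r$ made of three kinds of functions.

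- One is supported in $r\leqslant2\sqrt\delta/L$. By $|Ju|\leqslant e(u)$ and (2.7), it contributes at most $C\sqrt\delta L^{-1}(\Sigma^++L^{-2})$.
- One is supported in $(\frac14,4)$ and equals $1$ on $[\frac12,2]$. It contributes $\pi\sum_i r(\xi_i)^2+O(\varepsilon^{1/3})$.
- The others are dyadic bumps on strips $r\sim\lambda$, with $\lambda\gtrsim\sqrt\delta/L$.

By (2.7), the weighted energies $E_\lambda$ of these strips satisfy $E_\lambda\leqslant C(\delta+\min(\lambda^2,1))$ and $\sum E_\lambda\leqslant C$. The planar energy of a strip is thus at most $CE_\lambda/\lambda\leqslant C\sqrt\delta L+C\leqslant\pi L/2$. Its test function is $C\lambda$-Lipschitz, so by (2.5) it contributes at most $C\sqrt\varepsilon E_\lambda$. Summing proves the claim. ∎

## 3. Filament dynamics

In this section $u$ leapfrogs, with $\rho\geqslant1/\varepsilon$, for $s=Lt\in[0,S]$, where $S\geqslant1$. A prime denotes $d/ds$. At each time we apply Lemma 2.1 to the prepared map of Definition 1.1. All integrals are taken inside the ball where this map equals $u$.

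We write $f\equiv g$ if $f-g=f_0+f_1'$, with $f_1$ Lipschitz and $|f_0|+|f_1|\leqslant\varepsilon^{1/3}L^C$. This relation is preserved under multiplication by a function $m(s)$ with $|m|+|m'|\leqslant L^C$.

### 3.1. Motion of the cores and their quadrupole

Let $A=\operatorname{diag}(-1,-1,1)$.

**Proposition 3.1.** *Given $\theta>0$, the following holds if $\delta$, and then $\varepsilon$, are small. There is a path $\xi_i=(R,Z)+L^{-1/2}b_i$, with $\sum b_i=0$, $|\xi'|\leqslant C$ and $|\xi-\xi^*|\leqslant C\sqrt\varepsilon$, such that*
$$
b'\equiv F(b)+O(\theta), \tag{3.1}
$$
$$
Q(s):=\int_{|x-Ze_3|<L}\Pi:A\,dx\equiv Q_N-8\pi^2q(b)+O(\theta). \tag{3.2}
$$
*The constant $Q_N$ depends only on $N$.*

*Proof.* Let $4d$ be a positive lower bound for the $|b_{ij}|$ on $\mathcal K$. Let $\chi$ be a smooth cutoff equal to $1$ on $B(0,d)$ and supported in $B(0,2d)$, and set $\chi_L=\chi(\sqrt L\,\cdot)$. As in [5], we use test functions that are polynomial near the cores. By (2.7), the integral of $|\nabla u|^2$ over $\Omega$ near the rings is $O(\ln L)$.

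*(1) A Lipschitz path.* Fix $s_0$ and a unit vector $\mathbf c$. Let
$$
\zeta(X)=\mathbf c\cdot(X-a_i(s_0))\,\chi_L(X-a_i(s_0)).
$$
As long as $|a(s)-a(s_0)|\leqslant d/(2\sqrt L)$, the Hessian of $\zeta$ vanishes on the cores, and the right side of (2.3) is $O(L)$. Hence
$$
|\xi^*(s)-\xi^*(s_0)|\leqslant C|s-s_0|+C\sqrt\varepsilon .
$$
Since $a$ is continuous and $|a-\xi^*|\leqslant C/L$, this holds for all $|s-s_0|\leqslant\sqrt\varepsilon$. We let $\xi$ be the piecewise affine interpolation of $\xi^*$ with steps between $\sqrt\varepsilon/2$ and $\sqrt\varepsilon$.

Now let $\zeta(s,X)=\phi(X-p(s))$, where $p$ is one of the $\xi_i$ or is $(R,Z)$. Assume that $\phi$ is supported in $B(0,1/2)$ and $\|\phi\|_{C^2}\leqslant L^C$. By (2.3),
$$
L\Big(\int\zeta Ju\Big)'+Lp'\cdot\int\nabla\zeta\,Ju=\int\mathcal M_\zeta:\mathsf S .
$$
Replacing $Ju$ by $J_\xi$, we obtain
$$
\pi L\sum_i\xi_i'\cdot\nabla\zeta(\xi_i)\equiv\int\mathcal M_\zeta:\mathsf S. \tag{3.3}
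$$

*(2) Isotropy of the cores.* Take $p=\xi_i$, and take for $\phi$ the functions $X_1X_2\chi_L$ and $\frac14(X_2^2-X_1^2)\chi_L$. The left side of (3.3) vanishes. On $D_i$ the integrand is $\mathsf S_{rr}-\mathsf S_{zz}$ in the first case and $\mathsf S_{rz}$ in the second, up to $O(L^{-2}|\nabla u|^2)$. The integral over $\Omega$ is $O(\ln L)$. With Lemma 2.1(4), this gives
$$
\int_{D_i}\mathsf S\equiv\pi L\operatorname{Id}+O(\ln L). \tag{3.4}
$$

*(3) The law of motion.* Take $p=\xi_i$ and $\phi=(\mathbf c\cdot X)\chi_L$. By (3.4), the terms of $\mathcal M_\zeta$ with first derivatives contribute $-\pi L\mathbf c_2/r(\xi_i)+O(\ln L)$.

The terms with second derivatives are supported in $d\leqslant\sqrt L|X-\xi_i|\leqslant2d$. There we use (2.8), with $B=C\sqrt L$, to replace $\mathsf S$ by $v_\xi\otimes v_\xi$. At a further cost $O(\ln L)$, we replace $v_\xi$ by the planar field $v^0=\sum_j(X-\xi_j)^\perp/|X-\xi_j|^2$. The tensor $v^0\otimes v^0-\frac12|v^0|^2\operatorname{Id}$ is divergence free away from the $\xi_j$. Integrating by parts outside a small circle around $\xi_i$ gives
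$$
-\int\nabla\nabla^\perp\zeta:v^0\otimes v^0=2\pi\,\mathbf c\cdot\sum_{j\ne i}\frac{(\xi_i-\xi_j)^\perp}{|\xi_i-\xi_j|^2}.
$$
Therefore
$$
\xi_i'\equiv-\frac{(0,1)}{r(\xi_i)}+\frac2{\sqrt L}\sum_{j\ne i}\frac{b_{ij}^\perp}{|b_{ij}|^2}+O\big(\sqrt{\delta/L}\big).
$$
We expand $1/r(\xi_i)=1/R-b_{i,1}/(R^2\sqrt L)+O(1/L)$ and subtract the mean over $i$. This yields $b'\equiv F(b)+O(\sqrt\delta)$, which is (3.1).

For $M=\sum_ib_{i,1}b_{i,2}$, it follows that
$$
M'\equiv\sum_ib_{i,1}^2+2q(b)+O(\sqrt\delta). \tag{3.5}
$$

*(4) The quadrupole.* Let $\mathbb H_L=\{r^2+(z-Z)^2<L^2\}\cap\mathbb H$. By Lemma 2.1(2) and (3),
$$
Q=4\pi\int_{\mathbb H_L}(\mathsf S_{zz}-\mathsf S_{rr})r-2\pi^2N+O(\sqrt\delta). \tag{3.6}
$$
Write $Y=(r-R,z-Z)$ and take $\zeta=Y_1Y_2\chi_0(Y)$. Here $\chi_0$ is a fixed cutoff, equal to $1$ on $B(0,1/4)$ and supported in $B(0,1/2)$. Since $\sum b_i=0$, the left side of (3.3) is $\pi M'$. Thus
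$$
\int_{\mathbb H_L}(\mathsf S_{zz}-\mathsf S_{rr})r+\pi RM'\equiv\int_{\mathbb H_L}\mathcal N:\mathsf S,\qquad \mathcal N=r\operatorname{diag}(-1,1)+R\mathcal M_\zeta. \tag{3.7}
$$
For $|Y|\leqslant1/4$ we have
$$
\mathcal N:\mathsf S=Y_1(\mathsf S_{zz}-\mathsf S_{rr})+\frac Rr\big(Y_2\mathsf S_{rz}-Y_1\mathsf S_{rr}\big).
$$
In particular $\mathcal N=O(|Y|)$ there, and $\mathcal N(\xi_i)=O(L^{-1/2})$. We use (3.4), the identity $RY_1/r=Y_1-Y_1^2/r$, and $\sum b_i=0$. They show that
$$
\sum_i\int_{D_i}\mathcal N:\mathsf S\equiv\pi\sum_i\frac{b_{i,1}^2}{r(\xi_i)}+O(L^{-1/2}\ln L).
$$

On $\Omega\cap\mathbb H_L$, estimate (2.8) applies with $B=C$, so we may replace $\mathsf S$ by $v_\xi\otimes v_\xi$. For small $\lambda>0$, the region $|Y|\leqslant\lambda$ then contributes $O(\lambda+L^{-1/2}\ln L)$. Outside this region, dominated convergence applies as $\varepsilon,\delta\to0$, since $v_\xi$ tends, after a vertical translation, to $N$ times the field of a single unit ring. The integral over $\Omega\cap\mathbb H_L$ therefore tends to a constant $c_N$, uniformly in $s$.

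Inserting these two contributions and (3.5) into (3.7) gives
$$
\int_{\mathbb H_L}(\mathsf S_{zz}-\mathsf S_{rr})r\equiv c_N-2\pi q(b)+O(\theta).
$$
With (3.6), this proves (3.2). ∎

### 3.2. Persistent oscillation

**Lemma 3.1.** *Let $\mathcal K$ be radiating. There exist $\theta_0,c_0,S_0>0$ and a real even function $\varphi$, with $\widehat\varphi\in C_c^\infty(\mathbb R\setminus\{0\})$, such that the following holds. Let $S\geqslant S_0$, and let $b$ be a continuous path on $[0,S]$ with*
$$
\operatorname{dist}(b,\mathcal K)\leqslant\theta_0,\qquad\Big|b(s_2)-b(s_1)-\int_{s_1}^{s_2}F(b)\Big|\leqslant\theta_0\quad\text{for }|s_2-s_1|\leqslant1 .
$$
*Then $f=q(b)\mathbf 1_{[0,S]}$ satisfies $\int_0^S|\varphi*f|\geqslant c_0S$.*

*Proof.* For $n\geqslant2$, choose $\widehat\varphi_n\geqslant0$ smooth, even, and positive exactly on $\{1/n<|\omega|<n\}$.

Suppose that the statement fails for $\varphi_n$. Then there is a sequence of paths with $\theta_0\to0$ and $S\to\infty$, along which the mean of $|\varphi_n*f|$ tends to $0$. We can choose subintervals whose lengths tend to infinity and on which the integral of $|\varphi_n*f|$ tends to $0$. Centre them at the origin. By Ascoli's theorem, a subsequence converges locally uniformly to a complete orbit $b^n$ in $\mathcal K$, with $\varphi_n*q(b^n)=0$. For $m<n$ the quotient $\widehat\varphi_m/\widehat\varphi_n$ is a test function, so also $\varphi_m*q(b^n)=0$.

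If this happens for every $n$, a limit of the $b^n$ is a complete orbit $b$ in $\mathcal K$ with $\varphi_m*q(b)=0$ for all $m$. The Fourier transform of the bounded function $q(b)$ is then supported at $0$. So $q(b)$ is constant, which is excluded. ∎

## 4. Construction of the test wave

Set $\kappa=\varepsilon L/\sqrt2$ and $\mu=\kappa^2/L$. The function
$$
w(t,x)=\kappa^{-2}W(Lt,\kappa x)
$$
is admissible in (2.2) when $\partial_s^2W=\Delta W-\mu^2\Delta^2W$. The dispersion relation of this equation is $\omega(k)=k\sqrt{1+\mu^2k^2}$. We have $\nabla^2w(t,x)=(\nabla^2W)(Lt,\kappa x)$. With $\partial W=(\partial_sW,\nabla W)$,
$$
\|(\varepsilon\partial_tw,\nabla w)\|_{L^2}\leqslant C\kappa^{-5/2}\|\partial W\|_{L^2},\qquad\|(\varepsilon\partial_tw,\nabla w)\|_{L^\infty}\leqslant C\kappa^{-1}\|\partial W\|_{L^\infty}. \tag{4.1}
$$

The function $\mathcal Y(n)=\frac3{8\pi}(5\,n\cdot An-\operatorname{tr}A)$ satisfies $\int_{\mathbb S^2}n\otimes n\,\mathcal Y(n)\,dn=A$. With $\varphi$ from Lemma 3.1, define
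$$
\mathcal G(\tau,y)=-\frac1\pi\int_{\mathbb R^3}e^{iy\cdot k}\cos\big(\tau\omega(|k|)\big)\,\mathcal Y\Big(\frac k{|k|}\Big)\frac{\widehat\varphi(\omega(|k|))\,\omega'(|k|)}{|k|^4}\,dk .
$$
This is a real free wave, Schwartz in $y$. In polar coordinates we find
$$
\nabla^2\mathcal G(\tau,0)=\frac A\pi\int_0^\infty\widehat\varphi(\omega)\cos(\tau\omega)\,d\omega=\varphi(\tau)A. \tag{4.2}
$$

We write $\langle y\rangle=1+|y|$.

**Proposition 4.1.** *Let $\mathcal I$ be an interval of length $S\geqslant1$, let $|g|\leqslant\mathbf 1_{\mathcal I}$, and let $p:\mathbb R\to\mathbb R^3$ be $\nu$-Lipschitz with $\nu\leqslant1/4$. The free wave*
$$
W(s,y)=\int g(\sigma)\,\mathcal G\big(s-\sigma,y-p(\sigma)\big)\,d\sigma
$$
*satisfies, uniformly in small $\varepsilon$:*

1. *$|\nabla^2W(s,y)-(\varphi*g)(s)A|\leqslant C(|y-p(s)|+\nu)$ when $|y-p(s)|\leqslant1$.*
2. *$|\partial W(s,y)|+|\nabla^2W(s,y)|\leqslant C\langle y-p(s)\rangle^{-1/2}$.*
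3. *$\|\partial W(s)\|_{L^2}^2\leqslant CS$.*
4. *$\int_{\mathbb R\setminus\mathcal I}\|\nabla^2W(s)\|_{L^\infty}\,ds\leqslant C(L+\sqrt S)$.*

*Moreover, let $W$ be a finite sum of such waves, built on disjoint intervals of total length $S$ and with unrelated paths. Then*
$$
\|\partial W(s)\|^2_{L^2}\leqslant CLS,\qquad\|\partial W(s)\|_{L^\infty}\leqslant CL. \tag{4.3}
$$

*Proof.* Every derivative of $\mathcal G$ is a sum of two kernels of the type treated in Lemma A.1.

For (1), put $\tau=s-\sigma$. Then $|y-p(\sigma)|\leqslant|y-p(s)|+\nu|\tau|\leqslant1+|\tau|/4$. In this range $|\nabla^3\mathcal G|\leqslant C\langle\tau\rangle^{-3}$ by (A.2). We conclude by (4.2) and the mean value theorem.

Assertion (2) is (A.3) with $D=0$.

For (3), choose $m\in C_c^\infty(\mathbb R^3\setminus\{0\})$, nonnegative and equal to $1$ on the Fourier support of $\mathcal G$. Let $K$ be its kernel in Lemma A.1. By Plancherel's theorem,
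$$
\begin{aligned}
\|\partial W(s)\|_{L^2}^2&\leqslant C\sum_\pm\int m(k)\Big|\int g(\sigma)e^{\pm i\sigma\omega(|k|)-ip(\sigma)\cdot k}\,d\sigma\Big|^2dk\\
&\leqslant C\sum_\pm\iint_{\mathcal I^2}\big|K\big(\pm(\sigma-\sigma'),\,p(\sigma')-p(\sigma)\big)\big|\,d\sigma\,d\sigma'.
\end{aligned}
$$
By (A.3), the last expression is at most $CS$.

For (4.3), repeat this computation on the union of the intervals. In place of (A.3), use the bound $\int\sup_y|K(\tau,y)|\,d\tau\leqslant CL$, which follows from (A.1). The same bound for $\partial\mathcal G$ gives the $L^\infty$ estimate.

For (4), let $D=\operatorname{dist}(s,\mathcal I)$. By (A.3) and (A.1),
$$
\|\nabla^2W(s)\|_{L^\infty}\leqslant C\min\Big(\langle D\rangle^{-1}+\mu\langle D\rangle^{-1/2},\ S\mu^{-1}D^{-3/2}\Big).
$$
Integrate the first bound up to $D=S\mu^{-2}$, and the second beyond. ∎

## 5. Main result: the end of the leapfrogging

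### 5.1. Work done by the stress

**Proposition 5.1.** *Let $\mathcal K$ be radiating. There exist $\delta,c_1,S_1>0$ such that the following holds for small $\varepsilon$. Assume that the hypotheses of Theorem 1.1(i) hold for $s=Lt\in[0,S]$, with $S\geqslant S_1$. Then there is a wave $W$ as in Proposition 4.1, with $\mathcal I=[0,S]$, such that*
$$
\int_0^S\int_{\mathbb R^3}\Pi:(\nabla^2W)(s,\kappa x)\,dx\,ds\geqslant c_1S .
$$

*Proof.* Take the path of Proposition 3.1. For small $\theta$ and $\varepsilon$, it satisfies the hypotheses of Lemma 3.1. Set
$$
f=q(b)\mathbf 1_{[0,S]},\qquad g=-\operatorname{sign}(\varphi*f)\,\mathbf 1_{[0,S]},\qquad\gamma=\varphi*g,\qquad p=\kappa Ze_3 .
$$
We extend $p$ by constants, so that $\nu\leqslant C\kappa$.

Since $\varphi$ is a Schwartz function of mean zero, $|\gamma|+|\gamma'|\leqslant C$ and $\int_0^S\gamma=O(1)$. Since $\varphi$ is even, $\int\gamma f=\int g\,(\varphi*f)\leqslant-c_0S$. Hence (3.2) gives
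$$
\int_0^S\gamma Q\,ds\geqslant(8\pi^2c_0-C\theta)S-C .
$$

It remains to compare $\int\Pi:\nabla^2W\,dx$ with $\gamma Q$. We distinguish three regions.

- In $|x-Ze_3|<L$ the energy is $O(L)$, and $|\nabla^2W-\gamma A|\leqslant C\kappa L$ by Proposition 4.1(1). The error is $O(\kappa L^2)$.
- In $L\leqslant|x-Ze_3|\leqslant\rho-1$ the energy is $O(\delta+L^{-3})$ by (2.7), and $\nabla^2W$ is bounded.
- In the remaining region the energy is $O(\mathcal E)$. By Proposition 4.1(2), $|\nabla^2W|\leqslant C(\kappa\rho)^{-1/2}\leqslant C\mathcal E^{-1}L^{-1/2}$.

The total error is $O(\delta+L^{-1/2})$ at each time. We conclude by choosing first $\theta$ and $S_1$, then $\delta$, and finally $\varepsilon$. ∎

### 5.2. Proof of Theorem 1.1

*(i)* We may assume that $I=[0,T]$ and $S=LT\geqslant S_1$. By (2.2) and Proposition 5.1,
$$
\Lambda(T)-\Lambda(0)\geqslant c_1T .
$$
Define $\mathcal D(t)$ as in Lemma 2.1, now for the solution $u(t)$ itself and the path $\xi$. The hypotheses give $\mathcal D(t)\leqslant C\mathcal E$.

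Since $v_\xi$ is divergence free, we may replace $j$ by $j-v_\xi$ in $\Lambda$. On the tubes generated by the discs $D_i$, the function $|j|+|v_\xi|+|\eta|/\varepsilon$ has integral $O(1)$. Outside them,
$$
|j-v_\xi|\leqslant|\nabla u-iuv_\xi|+|\eta||v_\xi|+|\eta||\nabla u-iuv_\xi| .
$$
There the first two terms, and $\eta/\varepsilon$, have $L^2$ norm $O(\sqrt{\mathcal D})$. The last term has $L^1$ norm $O(\varepsilon\mathcal D)$. By (4.1) and Proposition 4.1(2) and (3),
$$
|\Lambda(t)|\leqslant C\kappa^{-5/2}\sqrt{LT\,\mathcal D(t)}+C\kappa^{-1}\mathcal E .
$$
Young's inequality now yields
$$
\varepsilon^5L^4\,T\leqslant C\big(\mathcal D(0)+\mathcal D(T)+\varepsilon^3\mathcal E\big). \tag{5.1}
$$
This proves (i).

*(ii)* It suffices to treat finitely many compact intervals. Set $S_k=L|I_k|$ and $S=\sum S_k$. We have $\mathcal E\geqslant L$ by Lemma 2.1(4).

Let $W_k$ be the wave given by Proposition 5.1 for $I_k$. Since $\|\Pi\|_{L^1}\leqslant C\mathcal E$ at all times, Proposition 4.1(4) bounds the integral of $|\Pi:\nabla^2W_k|$ over $s\notin LI_k$ by $C\mathcal E(L+\sqrt{S_k})$. This is at most $c_1S_k/2$ when $S_k\geqslant C\mathcal E^2$ with $C$ large.

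Apply (2.2) to $W=\sum W_k$ on an interval containing all the $I_k$. Then $\Lambda$ increases by at least $c_1S/(2L)$. On the other hand, (4.1), (4.3) and $|j|\leqslant(1+|\eta|)|\nabla u|$ give
$$
|\Lambda(t)|\leqslant C\kappa^{-5/2}\sqrt{\mathcal ELS}+C\mathcal E .
$$
Hence $S\leqslant C\mathcal EL^3\kappa^{-5}$, which is the claimed bound on $S/L$. ∎

### 5.3. Proof of Theorem 1.2

Write $u=u_\varepsilon$, and fix $\delta$ small enough for Theorem 1.1. By Lemma 2.1, $E(u)=H_\varepsilon(a^0)+o(1)$ and $\xi^*(0)=a^0+o(1/L)$.

We first relate the excess energy to $h$. Suppose that $u(t)$ is $\delta$-prepared at some point of $\mathcal A_\delta$. Let $\xi_i=(R,Z)+L^{-1/2}b_i$ and $\Sigma$ be as in Lemma 2.1. Applying Lemma 2.2 at the times $0$ and $t$, and letting $n\to\infty$, we obtain
$$
NL(R^2-1)+\sum_i\big(b_{i,1}^2-(b_{i,1}^0)^2\big)=O(\sqrt\delta\,\Sigma^+)+o(1).
$$
Thus $R=1+O(1/L)$. Substituting this relation into (2.4) gives
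$$
\Sigma=H_\varepsilon(a^0)-H_\varepsilon(\xi)+o(1)=\pi\big(h(b)-h(b^0)\big)+O(\sqrt\delta\,\Sigma^+)+o(1).
$$
Since $\Sigma\geqslant-\varepsilon^{1/4}$, after decreasing $\delta$ we have
$$
\tfrac12\Sigma^+-o(1)\leqslant\pi\big(h(b)-h(b^0)\big)\leqslant\tfrac32\Sigma^++o(1). \tag{5.2}
$$
In particular $\xi\in\mathcal A_\delta$.

We now construct the path. Let $T_1$ exceed the bound of Theorem 1.1(i) for $\mathcal E=1$. The test functions that define $\|\cdot\|_*$ are bounded by $r$, and $\nabla u$ is continuous in $L^2(\mathbb R^3)$. So $Ju$ is continuous in time for $\|\cdot\|_*$. Divide $[0,T_1]$ into steps $[t_n,t_{n+1}]$ on which it varies by at most $\sqrt\varepsilon$.

Set $a(0)=\xi^*(0)$ and $\Sigma(t)=E(u)-H_\varepsilon(a(t))$. Suppose that $a(t_n)=\xi^*(t_n)\in\mathcal A_\delta$ and $\Sigma(t_n)<\delta/2$. Then $u(t)$ is $\delta$-prepared at $a(t_n)$ throughout the next step. Hence $\xi^*(t)$ exists there and lies within $C\sqrt\varepsilon$ of $a(t_n)$. We put $a(t_{n+1})=\xi^*(t_{n+1})$ and interpolate affinely. By the preceding paragraph, $a(t)$ remains in $\mathcal A_\delta$.

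The solution therefore leapfrogs, with $\rho=\infty$, until the first time $T_\varepsilon$ at which $\Sigma=\delta/2$. By Theorem 1.1(i), this time exists and $T_\varepsilon\leqslant C\varepsilon^{-5}L^{-4}$. Then (5.2) gives $h(b(T_\varepsilon))\geqslant h(b^0)+\beta$, with $\beta=\delta/(5\pi)$.

Finally, let $S_1/L\leqslant t\leqslant T_\varepsilon$. We apply (5.1) on $[0,t]$, and then Lemma 2.1(2) and (5.2). They give
$$
\varepsilon^5L^4\,t\leqslant C\Sigma^+(t)+o(1)\leqslant C\big(h(b(t))-h(b^0)\big)+o(1).
$$
For smaller $t$ the left side is $o(1)$, and (5.2) suffices. ∎

## Appendix A. Asymptotics for the kernel

The first bound below is the usual dispersive estimate for this dispersion relation [14]. We include the proof because we also need to know where the kernel is concentrated.

**Lemma A.1.** *Let $m$ range over a bounded subset of $C_c^\infty(\mathbb R^3\setminus\{0\})$, and set*
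$$
K(\tau,y)=\int e^{i(y\cdot k-\tau\omega(|k|))}m(k)\,dk .
$$
*Then, uniformly in small $\mu>0$,*
$$
|K(\tau,y)|\leqslant C\langle\tau\rangle^{-1}\langle\mu^2\tau\rangle^{-1/2}, \tag{A.1}
$$
$$
|K(\tau,y)|\leqslant C\langle\tau\rangle^{-3}\qquad\text{if }|y|\leqslant1+|\tau|/4. \tag{A.2}
$$
*If $\tau\mapsto y(\tau)$ is $\frac14$-Lipschitz, $D\geqslant0$ and $\lambda=1+D+|y(0)|$, then*
$$
\int_{|\tau|\geqslant D}|K(\tau,y(\tau))|\,d\tau\leqslant C\big(\lambda^{-1}+\mu\lambda^{-1/2}\big). \tag{A.3}
$$

*Proof.* Stationary phase on the sphere gives
$$
K(\tau,y)=\langle y\rangle^{-1}\sum_\pm\int_0^\infty e^{i(\pm k|y|-\tau\omega(k))}m_\pm(k,y)\,dk,
$$
where the functions $m_\pm(\cdot,y)$ stay in a bounded subset of $C_c^\infty(0,\infty)$. On their support, $\omega'-1$ and its derivatives are $O(\mu^2)$, and $\omega''\geqslant c\mu^2$.

Set $d=|y|-|\tau|$, and fix a large constant $C_0$. If $|d|>C_0\mu^2|\tau|$, the first derivative of the phase is at least $|d|/2$ in modulus, and it controls the higher derivatives. Three integrations by parts give
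$$
|K|\leqslant C\langle y\rangle^{-1}\langle d\rangle^{-3}\leqslant C(1+|y|+|\tau|)^{-1}\langle d\rangle^{-2}.
$$
If $|d|\leqslant C_0\mu^2|\tau|$, then $|y|\sim|\tau|$, and van der Corput's lemma gives $|K|\leqslant C\langle\tau\rangle^{-1}\langle\mu^2\tau\rangle^{-1/2}$. These two bounds imply (A.1) and (A.2).

Along the path, $d(\tau)$ is monotone on each half-line, with slope at least $3/4$ in modulus. Also $1+|y(\tau)|+|\tau|\geqslant c\lambda$ for $|\tau|\geqslant D$. The first region therefore contributes at most $C/\lambda$ to (A.3).

In the second region, $|\tau|\sim|y(0)|$. This region has measure at most $C\mu^2|y(0)|$, and it meets $\{|\tau|\geqslant D\}$ only if $\lambda\sim\langle y(0)\rangle$. It contributes at most $C\lambda^{-1}(\mu^2\lambda)^{1/2}$, which proves (A.3). ∎
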